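\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}^3}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ric}{Ric}

\title{Large injectivity radius and small covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $Y$ be a closed orientable three-manifold and $n$ a positive integer. We construct closed hyperbolic three-manifolds of arbitrarily large injectivity radius whose fundamental groups have the same permutation representations of degree $n$ as $\pi_1Y$. In particular, a large injectivity radius does not force a cover of bounded degree with positive first Betti number, or indeed any non-trivial cover of bounded degree.
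\end{abstract}

\section{Introduction}

All surfaces and three-manifolds below are orientable, and closed three-manifolds are connected. The \emph{systole} $\sys M$ of a Riemannian manifold is the infimum of the lengths of its essential loops. For a complete metric of negative curvature it is twice the injectivity radius. If $G$ is a finitely generated group, then $G(n)$ is the quotient of $G$ by the intersection of all subgroups of index at most $n$. This group is finite, and every homomorphism $G\to\Sym(n)$ factors through it. Closed three-manifolds $M$ and $Y$ are \emph{$n$--equivalent} if $\pi_1M(n)\cong\pi_1Y(n)$. In that case their covers of degree at most $n$ correspond bijectively.

Cooper asked whether a closed hyperbolic three-manifold of sufficiently large injectivity radius must have positive first Betti number \cite[Problem 3.58]{Kirby}. Calegari and Dunfield \cite{CD} gave counterexamples assuming conjectures in number theory, and Boston and Ellenberg \cite{BE} removed the assumptions. These examples all cover one manifold. So, by Agol's theorem \cite{Agol}, they have covers of uniformly bounded degree with $b_1>0$. The same is true of any family obtained in the usual way, as finite covers of a fixed manifold. This leaves the bounded-degree form of Cooper's question: \emph{are there $R$ and $n$ such that every closed hyperbolic three-manifold of injectivity radius greater than $R$ has a cover of degree at most $n$ with $b_1>0$?} We show that there are not. In fact the injectivity radius places no restriction at all on the covers of bounded degree.

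\begin{theorem}\label{main}
Let $Y$ be a closed three-manifold, $n$ a positive integer and $R>0$. Then there is a closed hyperbolic three-manifold which is $n$--equivalent to $Y$ and has injectivity radius greater than $R$ at every point.
\end{theorem}

\begin{corollary}\label{nocovers}
For all $n\ge2$ and $R>0$ there is a hyperbolic rational homology sphere of injectivity radius greater than $R$ whose fundamental group has no proper subgroup of index at most $n$.
\end{corollary}

The closest earlier result is due to Brock and Dunfield \cite{BD}. They prescribe $H_1(M;\Z)$ and make the injectivity radius large outside a small proportion of the volume. Theorem \ref{main} has no exceptional set and controls non-abelian quotients, but it says nothing about homology at primes larger than $n$. Sawin and Wood \cite{SW} determined which finite lists of finite quotients can be required and forbidden for a closed three-manifold group. By Theorem \ref{main} their answer is unchanged if one insists on a large injectivity radius.

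Like Brock and Dunfield, we insert into a Heegaard splitting high powers of a pseudo-Anosov map whose mapping torus has large injectivity radius. This leaves short geodesics in the two handlebodies. The new step is to replace each handlebody by a finite cover with no short geodesics, and then to undo the covering, one sheet at a time, by branching over knots in the long product region. The topology of this step is in Section \ref{top}. In Section \ref{geom} we place the knots in wide tubes, smooth the branching in the manner of Gromov and Thurston \cite{GT}, and obtain the hyperbolic metric from theorems of Namazi and Souto \cite{NS} and Hamenst\"adt and J\"ackel \cite{HJ}.

\section{Handlebodies and branched covers}\label{top}

We begin with a standard observation.

\begin{lemma}\label{reglue}
Let $\Sigma_1,\dots,\Sigma_m$ be disjoint closed connected surfaces in a closed three-manifold $M_0$, and let $f_i$ be an orientation-preserving homeomorphism of $\Sigma_i$. Form $M_k$ by cutting along each $\Sigma_i$ and regluing by $f_i^k$. Given $n$, there is $k_0>0$ such that $M_k$ is $n$--equivalent to $M_0$ whenever $k_0$ divides $k$.
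\end{lemma}

\begin{proof}
Isotope $f_i$ to fix a base point. It then induces an automorphism of the finite group $\pi_1\Sigma_i(n)$. Let $k_0$ be a common multiple of the orders of these automorphisms. Van Kampen's theorem presents $\pi_1M_k$ in terms of the groups of the complementary pieces and the two maps of each $\pi_1\Sigma_i$ into them. The only dependence on $k$ is that one of these two maps is precomposed with $f_{i*}^k$. Let $Q_k$ be the quotient of $\pi_1M_k$ obtained by killing both images of $\ker[\pi_1\Sigma_i\to\pi_1\Sigma_i(n)]$ for every $i$. Every homomorphism $\pi_1M_k\to\Sym(n)$ factors through $Q_k$, so $\pi_1M_k(n)=Q_k(n)$. If $k_0$ divides $k$ then $Q_k\cong Q_0$.
\end{proof}

The next proof uses the edge-switching argument of Erd\H{o}s and Sachs \cite{ES}.

\begin{lemma}\label{perm}
Let $G$ be free on $a_1,\dots,a_g$ and let $E\subset G\setminus\{1\}$ be finite. Then there are $d$ and $\rho\colon G\to\Sym(d)$ such that $\rho(a_1)$ is a $d$--cycle and no element of $\rho(E)$ has a fixed point.
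\end{lemma}

\begin{proof}
Let $\ell\ge2$ bound the word lengths of the elements of $E$, and let $\beta$ be the number of elements of $G$ of length at most $\ell+2$. If the Schreier graph of an action has girth greater than $\ell$, then no element of $E$ has a fixed point. By residual finiteness there is such an action on $d$ points for some $d>2\beta$. Among all such actions on $d$ points, choose one in which $a_1$ has the fewest cycles.

Suppose there is more than one. One cycle and its complement cannot both have at most $\beta$ points. So there are points $u,v$, in different cycles, at distance greater than $\ell+2$. Replace the $a_1$--edges $u\to u'$ and $v\to v'$ by $u\to v'$ and $v\to u'$. This merges two cycles, so the new graph has a circuit of length at most $\ell$, which must use a new edge. No path of length less than $\ell$ in the old graph joins $\{u,u'\}$ to $\{v,v'\}$. Hence the circuit uses both new edges and contains a path of old edges from $u$ to $u'$. Adding the deleted edge $u\to u'$ gives a circuit of length at most $\ell$ in the old graph, which is a contradiction.
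\end{proof}

\noindent\textbf{Definitions}\quad Let $F$ be a closed connected surface. A \emph{plat} is a knot in the interior of $F\times[0,1]$ made of a two-strand braid and two embedded arcs, the \emph{caps}, which lie in the top and bottom levels of the braid. A \emph{stack} is a link whose components are plats occupying disjoint intervals of levels. A branched cover, possibly disconnected, is \emph{simple} if the monodromy of every meridian of the branch link is a transposition. If $H$ is a handlebody, we use a basis $a_1,\dots,a_g$ of $\pi_1H$ dual to a system of meridian discs $D_1,\dots,D_g$, and write $H_\rho$ for the cover with monodromy $\rho$.

\begin{lemma}\label{sheets}
Let $H$ be a handlebody with boundary $F$, and let $\rho\colon\pi_1H\to\Sym(d)$ send $a_1$ to a $d$--cycle. Then there is a simple $d$--fold cover $W\to F\times[0,1]$, branched over a stack, with the following properties.
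\begin{enumerate}
\item Over $F\times0$ it is $\partial H_\rho$, and over $F\times1$ it consists of $d$ copies of $F$.
\item $H_\rho\cup W$ is homeomorphic to the interior connected sum of $d$ copies of $H$, by a map which is the identity on each boundary copy of $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $d$, the case $d=1$ being trivial. Write $\rho(a_i)=\tau_i\rho'(a_i)$, where $\rho'(a_i)$ fixes $d$ and $\tau_i$ is either the identity or a transposition $(j_i\ d)$. Then $\rho'(a_1)$ permutes $1,\dots,d-1$ cyclically. Let $H'$ be the $(d-1)$--fold cover of $H$ given by $\rho'$.

Let $\Gamma$ be a spine of $H$ consisting of loops $a_i$, with $a_i$ meeting $D_i$ once and missing the other discs. Identify $H\setminus\Gamma$ with $F\times(0,1]$ so that $D_i\setminus\Gamma=\partial D_i\times(0,1]$. Let $U$ be a small unknotted plat in a ball disjoint from $\Gamma$. Consider the cover of $H$, branched over $U$, with monodromy $\rho'$ on $\pi_1H$ and $(1\ d)$ on the meridian. Its total space is $H'\#H$. We now isotope $U$, carrying the cover along, and allow $U$ to cross the edges of $\Gamma$.

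Fix a point $z\in F\setminus\bigcup\partial D_i$. Suppose that $U$ is a plat in $H\setminus\Gamma$ whose lower cap is a short arc near $z$. Let $\sigma$ be the monodromy of $\Gamma$. Let $\tau$ be the monodromy of a meridian of the lower cap, joined to the vertex of $\Gamma$ by a path which runs down and misses the $D_i$. There are two moves.

\smallskip
(A) Drag the lower cap around a loop in $F$ representing $w\in\pi_1H$, lowering it as it goes. The two strands trail behind it, so $U$ is still a plat. This leaves $\sigma$ unchanged and conjugates $\tau$ by $\sigma(w)^{\pm1}$.

\smallskip
(B) Drag the lower cap through $F\setminus\bigcup\partial D_j$ until it is a short arc of $\partial D_i\times t$. The part of $D_i$ at or below level $t$ meets $U$ only in this arc. Push the arc across that disc to the complementary arc of $\partial D_i\times t$. The knot crosses $\Gamma$ once, on the loop $a_i$. If $D_i$ is approached from the appropriate side, this replaces $\sigma(a_i)$ by $\tau\sigma(a_i)$ and leaves the other $\sigma(a_j)$ unchanged. Tilt the long arc so that it descends from one of its ends, and extend the strand at its other end straight down to meet it. Now $U$ is again a plat with a short lower cap, which we drag back to $z$. The based meridian of the strand that was extended straight down is never crossed, so $\tau$ is unchanged.

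\smallskip
Initially $\sigma=\rho'$ and $\tau=(1\ d)$. As long as $\sigma(a_1)=\rho'(a_1)$, move (A) with a power of $a_1$ changes $\tau$ to any desired $(j\ d)$. We may therefore use move (B) to multiply $\sigma(a_i)$ by $\tau_i$, for $i=g,g-1,\dots,1$ in this order. At the end $\sigma=\rho$.

The preimage of a small neighborhood of $\Gamma$ is now $H_\rho$. Thus $H'\#H$ is the union of $H_\rho$ and a simple cover of a collar of $\partial H$, branched over one plat. To the boundary component $\partial H'$ attach the branched cover given by induction for $H'$, and to the other boundary component attach a product.
\end{proof}

\begin{lemma}\label{triple}
Let $Y$ be a closed three-manifold and let $V$ be a handlebody of sufficiently large genus $g$, with boundary $F$. Then there are handlebodies $H_1,H_2$ with boundary $F$ such that
\[
H_1\cup_FH_2\cong Y,\qquad H_1\cup_FV\cong H_2\cup_FV\cong S^3.
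\]
\end{lemma}

\begin{proof}
The manifold $Y$ has an open book with planar page $P$; see \cite[Chapter 10]{Rolfsen}. After stabilizing we may suppose that $P$ has $g+1$ boundary circles. Two pages form a surface of genus $g$ which splits $Y$ into two copies $H_1,H_2$ of $P\times I$. Any $g$ of the binding circles cut this surface into a connected planar surface. They are therefore the meridians of a handlebody, which we identify with $V$. Attaching two-handles to $P\times I$ along these circles gives a ball, so $H_i\cup V\cong S^3$.
\end{proof}

\section{Large injectivity radius}\label{geom}

We first fix a model. Let $F_0$ be the torus $\R^2/\Z^2$ with a handle attached in a small disc at the center of the unit square. Let $\theta\colon F_0\to\R^2/\Z^2$ collapse the handle. Choose simple loops $e_1,\dots,e_4$, based at the origin and otherwise disjoint, which cut $F_0$ into a disc, with $e_1$ the horizontal circle. Let $h_0$ be a diffeomorphism of $F_0$ which fixes the origin, acts trivially on homology, and lies in a pseudo-Anosov class \cite{Thurston}. Its mapping torus $Y_0$ is hyperbolic by Thurston's theorem \cite{Otal}. Let $e_0$ be the vertical loop in $Y_0$ through the origin. Since $\theta h_0$ is homotopic to $\theta$ relative to the origin, $\theta$ extends to a Lipschitz map $Y_0\to\R^2/\Z^2$ which is constant on $e_0$. The letter $C$ denotes constants that depend only on these choices.

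Let $F$ be a finite connected cover of $F_0$. The preimages of the origin are its \emph{vertices}, and the lifts of $e_1,\dots,e_4$ are its \emph{edges}. Let $Z_F\cong F\times\R$ be the corresponding cover of $Y_0$. The fibration of $Y_0$ lifts to a \emph{height} function $Z_F\to\R$. By residual finiteness $\sys Z_F$ can be made as large as we like, and it does not decrease on passing to a cover of $F$.

Some power $h_0^\nu$ lifts to a map $h\colon F\to F$ fixing every vertex. Then $Z_F$ consists of isometric copies of $F\times[0,\nu]$ glued end to end by $h$. We call the gluing surfaces \emph{seams}, number them by $\Z$, and identify each with $F$ as the bottom of the copy above it. Vertical lines through vertices cover $e_0$, and edges in seams cover $e_1,\dots,e_4$. We are free to replace $h$ by a power.

\medskip
We need two results from the literature. Call a handlebody with boundary $F$ \emph{generic} if neither invariant lamination of $h$ lies in the closure $\Delta$ of its meridians in $\mathcal{PML}(F)$. The set $\Delta$ is nowhere dense \cite{Masur}. So there is a pseudo-Anosov map $f$ whose attracting lamination is outside $\Delta$ and whose repelling lamination differs from those of $h$. High powers of $f$ move both laminations of $h$ off $\Delta$. Thus any handlebody becomes generic when its boundary is reparametrized by any sufficiently high power of a suitable map.

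\begin{theorem}[Namazi and Souto \cite{NS}]\label{NS}
Let $H$ be a generic handlebody with boundary $F$, and choose an end of $Z_F$. Then the interior of $H$ has a complete hyperbolic metric with the following properties.
\begin{enumerate}
\item[(a)] Every sequence of base points leaving all compact sets has a subsequence with geometric limit $Z_F$.
\item[(b)] For each $A>0$ and all large $k$, the slab of $Z_F$ between heights $-A$ and $A$ embeds in the interior of $H$, in such a way that the induced metrics converge smoothly to that of $Z_F$ as $k\to\infty$. The image of the seam at height zero bounds a compact handlebody, on the side away from the chosen end. This handlebody is $H$ with its boundary reparametrized by $h^{\pm k}$, the sign depending on the end.
\end{enumerate}
\end{theorem}

We say that this metric is \emph{asymptotic} to the chosen end. Property (b) passes to finite covers of $H$, once $h$ is replaced by a power which lifts. Property (a) implies that if $\sys Z_F>2s$, then only finitely many conjugacy classes of $\pi_1H$ contain loops of length at most $s$. Indeed all essential loops of that length lie in a compact set.

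The second result extends unpublished work of Tian. It is the case $n=3$, $\delta=\Lambda=1$ of \cite[Theorem 1]{HJ}.

\begin{theorem}[Hamenst\"adt and J\"ackel]\label{HJ}
There is $\varepsilon>0$ with the following property. Let $(M,\bar g)$ be a closed Riemannian three-manifold with injectivity radius at least $1$, sectional curvatures within $\varepsilon$ of $-1$, and $|\nabla\Ric|\le1$. Suppose that for every $x\in M$
\begin{equation}\label{integral}
\int_Me^{-d(x,y)}\,|\Ric+2\bar g|^2(y)\,dy\le\varepsilon^2 .
\end{equation}
Then $M$ has a hyperbolic metric which is $2$--bi-Lipschitz to $\bar g$.
\end{theorem}

Our next task is to put a stack into wide tubes. Let $b$ be a large integer and let $T=\R^2/100b\,\Z^2$, with the maximum norm. Let $F_b$ be the corresponding cover of $F_0$; it is $T$ with a handle in each unit square. From now on $F$ covers $F_b$, so $\theta$ lifts to maps $F\to T$ and $Z_F\to T$. Fix a lift $\kappa\subset F$ of $e_1^{10b}$ which runs from a vertex over $(0,0)$ to a vertex over $(10b,0)$.

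\medskip
\noindent\textbf{Definition}\quad A plat is \emph{spread} if both caps are copies of $\kappa$, the braid is a sequence of steps in which one point runs along an edge while the other rests at a vertex, and the images of the two points in $T$ are always at least $b$ apart.

\begin{lemma}\label{spread}
If $b\ge C$, then every plat is isotopic to a spread plat, within any open interval of levels containing it.
\end{lemma}

\begin{proof}
Any arc in $F$ is isotopic to $\kappa$, with either orientation. Absorbing these isotopies into the braid, we may assume that the caps are $\kappa$ and that the braid is pure. After a perturbation its two points always have distinct images in $F_b$. A homotopy of the projected braid lifts to $F$, so we may assume $F=F_b$.

Let $x=(0,0)$ and $p=(10b,0)$ be the two points. The pure braid group is generated by loops in which only one of them moves. By symmetry we consider a loop traced by $x$. Let $q$ be the horizontal segment from $p$ to $p'=(20b,0)$. Let $O$ and $O'$ be the sets of points of $F_b\setminus q$ whose images in $T$ are more than $2b$ from $p$ and from $p'$ respectively. These connected open sets cover $F_b\setminus q$, and their intersection is connected and contains $x$. Hence $\pi_1(F_b\setminus p)=\pi_1(F_b\setminus q)$ is generated by loops in $O$ and loops in $O'$.

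Along a loop in $O$ the two points stay $2b$ apart. For a loop in $O'$, first slide the second point along $q$ to $p'$, then run the loop, and then slide the second point back. This is the same braid, because the loop misses $q$, and again the points stay $2b$ apart. Finally homotope each path into the edges. This moves its image in $T$ by at most $C$.
\end{proof}

Let $L$ be a stack of spread plats. We picture each step as a horizontal edge, and call the steps and caps \emph{events}. Define a link $L_k\subset Z_F$ by putting the $j$th event in seam number $jk$ and joining successive events of each plat by vertical segments through vertices. Topologically, $(Z_F,L_k)$ comes from $(F\times\R,L)$ by cutting between successive events and regluing by $h^k$.

\begin{lemma}\label{straight}
For every $r$ there is $b_0$ such that the following holds whenever $k\ge b\ge b_0$ and $\sys Z_F\ge b_0$. The link $L_k$ is isotopic to a geodesic link $L^*$, by an isotopy which moves points at most $C$. The $r$--neighborhood of $L^*$ is a disjoint union of embedded tubes. Every ball of radius $D\ge1$ in $Z_F$ meets $L^*$ in total length at most $CD$.
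\end{lemma}

\begin{proof}
The map $(\theta,\text{height})\colon Z_F\to T\times\R$ is $C$--Lipschitz. The image of $L_k$ consists of vertical segments, straight horizontal caps, and steps of bounded size. At each height there are at most two vertical segments, and they are at least $b$ apart. Different events are at least $k\ge b$ apart in height. This gives three facts.
\begin{enumerate}
\item An arc of $L_k$ of length $\ell\le b/C$ has endpoints at least $\ell/C-C$ apart.
\item Two points of $L_k$ at distance $D\le b/C$ are joined by an arc of $L_k$ of length at most $C(D+1)$.
\item A ball of radius $D\ge1$ meets $L_k$ in total length at most $CD$.
\end{enumerate}
By (1) and the local-to-global principle, for large $b_0$ the lifts of $L_k$ to $\HH$ are uniform quasi-geodesics. So $L_k$ uniformly fellow-travels its geodesic representative $L^*$, and (3) gives the bound on length. If two different lifts come within $D\le b/C$ of each other, then (2) gives an essential loop in $Z_F$ of length at most $C(D+1)$. Thus the distance between different lifts tends to infinity with $b_0$. This gives the tubes.

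It remains to see that $L_k$ is not knotted inside these tubes. Let $e$ be $e_0$ or $e_1$. The cover $\HH/\langle e\rangle$ of $Y_0$ is a plane bundle over the circle with $e_0$ as a section, or is $(\text{annulus})\times\R$ with $e_1$ as the core of one level. In both cases the complement of $e$ has fundamental group $\Z^2$. Hence the exterior of $e$ in a large tube about the closed geodesic is a thickened torus, and a compactly supported isotopy takes $e$ to that geodesic. This lifts to a periodic isotopy of $\HH$, supported in a bounded neighborhood of the axis.

A lift of $L_k$ consists of long segments of lifts of $e_0$ and $e_1$, joined at corners. Up to the action of $\pi_1Y_0$ there are finitely many kinds of corner. Extend the two segments at a corner to rays. The resulting line consists either of an upward and a downward ray joined by a horizontal edge, or of a vertical ray and a horizontal ray. It is visibly unknotted in $\widetilde F_0\times\R$. Apply the periodic isotopies along the two rays, damped out near the corner. We get an unknotted line which is geodesic outside a compact set. Two unknotted arcs in a ball with the same endpoints are isotopic relative to the boundary. So a further compactly supported isotopy makes the line transverse to all planes orthogonal to the geodesic with the same endpoints.

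Fix these isotopies for each kind of corner, and perform them along $L_k$. They are supported within distance $C$ of $L_k$, and so take place in disjoint embedded tubes. As $b_0\to\infty$, the geodesic $L^*$ converges near each corner to the geodesic of that corner. Far from the corners it is $C^1$--close to the axes. So for large $b_0$ the isotoped link is transverse to the discs orthogonal to $L^*$, and meets each of them once. Push it radially to $L^*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $r>\max(16,32R)$, large enough for the estimates below; this requirement depends only on $\varepsilon$ and the constants $C$. Take $b$ and $s$ greater than both $b_0(r)$ and $4r$, with $b$ large enough for Lemma \ref{spread}.

\medskip
\noindent\textbf{The handlebodies}\quad Choose a cover $F'$ of $F_b$ with $\sys Z_{F'}>2s$, whose genus is large enough for Lemma \ref{triple}. Take a generic handlebody with boundary $F'$. It has two hyperbolic metrics, asymptotic to the two ends of $Z_{F'}$. Each has only finitely many classes of loops of length at most $s$. By residual finiteness there is a finite cover $V$ of this handlebody whose systole exceeds $s$ in both metrics. Let $F=\partial V$.

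Let $H_1,H_2$ be given by Lemma \ref{triple}. Make them generic by reparametrizing their boundaries by high and highly divisible powers of suitable maps. By Lemma \ref{reglue}, the manifold $H_1\cup H_2$ is now $n$--equivalent to $Y$, and each $H_i\cup V$ is $n$--equivalent to $S^3$. Give $H_1$ the metric asymptotic to the upper end of $Z_F$, and $H_2$ the metric asymptotic to the lower end. Apply Lemma \ref{perm} to representatives of the classes of essential loops of length at most $s$. This gives a cover $\widetilde H_i\to H_i$, of some degree $d_i$, with systole greater than $s$, to which Lemma \ref{sheets} applies. Let $W_i$ be the resulting branched cover. By Lemma \ref{spread} we may assume that its plats are spread.

\medskip
\noindent\textbf{The manifold}\quad The boundary of $\widetilde H_i\cup W_i$ consists of $d_i$ copies of $F$. Turn $\widetilde H_2\cup W_2$ upside down and glue one of its boundary components to one of those of $\widetilde H_1\cup W_1$. Attach a copy of $V$ to every other boundary component. By Lemma \ref{sheets} the result is
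\[
M_0=(H_1\cup H_2)\ \#\ (d_1-1)(H_1\cup V)\ \#\ (d_2-1)(H_2\cup V).
\]
Every homomorphism $\pi_1(H_i\cup V)\to\Sym(n)$ is trivial, so $M_0$ is $n$--equivalent to $Y$.

The two stacks, one above the other, form a single stack. Count the bottom level, the top level and the level where $W_1$ meets $W_2$ as three more events. These contain no part of the link and do not affect Lemma \ref{straight}. Over each level between successive events we have a cover of $F$ branched over at most two vertices. Replace $h$ by a power which lifts to all of these finitely many covers and preserves their components. Now cut between successive events and reglue by the $k$th powers of the lifts. Also reattach $\widetilde H_1$, $\widetilde H_2$ and the copies of $V$ by the $\pm k$th powers that occur in Theorem \ref{NS}(b). Call the result $M_k$. By Lemma \ref{reglue} it is $n$--equivalent to $Y$ for all sufficiently divisible $k$. We show that for all large $k$ it is hyperbolic with injectivity radius greater than $R$.

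\medskip
\noindent\textbf{The metric}\quad Let $W\subset M_k$ be the part that comes from $W_1\cup W_2$. It maps to $Z_F$ with branching over $L_k$, which we replace by $L^*$ using Lemma \ref{straight}. Pull back the metric of $Z_F$. Since the branching is simple, $W$ is hyperbolic except for a cone angle of $4\pi$ along a link that maps \emph{homeomorphically} onto $L^*$.

Near each of its boundary components, $W$ is isometric to part of a slab in a fixed finite cover of $Z_F$. Use Theorem \ref{NS}(b) to identify this slab with a slab in the adjacent handlebody, and interpolate between the two metrics within height $1$ of the seam. We take $A$ so large that the slab contains the $2s$--neighborhood of the region of interpolation. The number and volume of these regions are bounded independently of $k$. In them the curvature tends to $-1$, and its derivative to $0$, as $k\to\infty$.

Near the cone locus the metric is
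\[
du^2+\sinh^2u\,d\varphi^2+\cosh^2u\,dz^2,\qquad 0\le u\le r,\quad\varphi\in\R/4\pi\Z,
\]
modulo a translation in $(\varphi,z)$. Replace it for $u\le r-1$ by
\[
du^2+\tfrac14\sinh^2(u+\log2)\,d\varphi^2+\tfrac14\cosh^2(u+\log2)\,dz^2,\qquad u\ge-\log2 .
\]
This is a non-singular hyperbolic tube whose core is half as long as before. On the \emph{shell} $r-1\le u\le r$ all four warping functions equal $\frac12e^u(1+O(e^{-2r}))$, and so do their derivatives. Interpolating there with a fixed cut-off function changes the curvature and its derivative by at most $Ce^{-2r}$. This defines a smooth metric $\bar g$ on $M_k$ which satisfies the two curvature hypotheses of Theorem \ref{HJ}. The map $P\colon W\to Z_F$, which collapses the regions $u\le0$ to $L^*$, is $2$--Lipschitz for $\bar g$.

We check \eqref{integral}. The contribution of the slabs tends to zero as $k\to\infty$. The shell over a unit length of $L^*$ has volume at most $Ce^{2r}$, so the integral of $|\Ric+2\bar g|^2$ over it is at most $Ce^{-2r}$. The length of $L^*$ grows at most linearly in $k$. So the contribution of the shell points $y$ with $d(x,y)>\sqrt k$ also tends to zero, uniformly in $x$. The distance from the shells to $\partial W$ grows at least linearly in $k$. So if $y$ is a shell point with $d(x,y)\le\sqrt k$, then a shortest path from $x$ to $y$ lies in $W$. If $y$ lies over $y^*\in L^*$, it follows that $2d(x,y)\ge d(Px,y^*)-r$. These points therefore contribute at most
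\[
Ce^{-2r}\int_{L^*}\min\bigl(1,e^{(r-d(Px,y^*))/2}\bigr)\,dy^*\ \le\ Cre^{-2r},
\]
by the length bound in Lemma \ref{straight}. By the choice of $r$ this is less than $\varepsilon^2/2$. Hence \eqref{integral} holds for large $k$.

Finally we claim that $\sys(M_k,\bar g)\ge r/8$. Since $\bar g$ is negatively curved, it suffices to rule out a closed geodesic $\gamma$ of length less than $r/8$, and any such $\gamma$ is essential.

\medskip
\noindent\textbf{Case (i)}\quad $\gamma$ meets the region $u\le r/2$ of one of the new tubes.

\medskip
Then $\gamma$ lies in the hyperbolic tube $u\le r-1$, so it is a multiple of the core. The core has length at least $\frac12\sys Z_F>s>r/8$, which is impossible.

\medskip
\noindent\textbf{Case (ii)}\quad $\gamma$ meets one of the handlebodies, or the adjacent region of interpolation.

\medskip
By the choice of $A$, on the $r$--neighborhood of $\gamma$ the metric $\bar g$ is $2$--bi-Lipschitz to the hyperbolic metric of $\widetilde H_1$, $\widetilde H_2$ or $V$. These have systole greater than $s>4r$. So $\gamma$ lies in an embedded ball and is inessential.

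\medskip
\noindent\textbf{Case (iii)}\quad Neither of the above holds.

\medskip
Then $\gamma$ lies in $W$. In the cone metric it has length less than $r/4$ and is at distance at least $r/2$ from the cone locus. The ball of radius $r/4$ about a point of $\gamma$, in that metric extended over the slabs, contains no singular points. Since $\sys Z_F>2s$, it maps isometrically onto an embedded ball in $Z_F$. Again $\gamma$ is inessential. The claim follows.

\medskip
So $\bar g$ has injectivity radius at least $r/16\ge1$, and Theorem \ref{HJ} applies. The hyperbolic metric on $M_k$ has injectivity radius at least $r/32>R$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{nocovers}]
Apply Theorem \ref{main} with $Y=S^3$. For the resulting manifold $M$ the group $\pi_1M(n)$ is trivial, so $\pi_1M$ has no proper subgroup of index at most $n$. In particular it does not map onto $\Z/2$, and therefore $b_1(M)=0$.
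\end{proof}

\begin{thebibliography}{99}

\bibitem{Agol}
\textbf{I Agol}, \emph{The virtual Haken conjecture}, with an appendix by I Agol, D Groves and J Manning, Doc. Math. 18 (2013) 1045--1087

\bibitem{BE}
\textbf{N Boston}, \textbf{J\,S Ellenberg}, \emph{Pro-$p$ groups and towers of rational homology spheres}, Geom. Topol. 10 (2006) 331--334

\bibitem{BD}
\textbf{J\,F Brock}, \textbf{N\,M Dunfield}, \emph{Injectivity radii of hyperbolic integer homology 3--spheres}, Geom. Topol. 19 (2015) 497--523

\bibitem{CD}
\textbf{F Calegari}, \textbf{N\,M Dunfield}, \emph{Automorphic forms and rational homology 3--spheres}, Geom. Topol. 10 (2006) 295--329

\bibitem{ES}
\textbf{P Erd\H{o}s}, \textbf{H Sachs}, \emph{Regul\"are Graphen gegebener Taillenweite mit minimaler Knotenzahl}, Wiss. Z. Martin-Luther-Univ. Halle-Wittenberg Math.-Natur. Reihe 12 (1963) 251--257

\bibitem{GT}
\textbf{M Gromov}, \textbf{W Thurston}, \emph{Pinching constants for hyperbolic manifolds}, Invent. Math. 89 (1987) 1--12

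\bibitem{HJ}
\textbf{U Hamenst\"adt}, \textbf{F J\"ackel}, \emph{Stability of Einstein metrics and effective hyperbolization in large Hempel distance}, arXiv:2206.10438

\bibitem{Kirby}
\textbf{R Kirby} (editor), \emph{Problems in low-dimensional topology}, from: ``Geometric topology (Athens, GA, 1993)'', AMS/IP Stud. Adv. Math. 2.2, Amer. Math. Soc. (1997) 35--473

\bibitem{Masur}
\textbf{H Masur}, \emph{Measured foliations and handlebodies}, Ergodic Theory Dynam. Systems 6 (1986) 99--116

\bibitem{NS}
\textbf{H Namazi}, \textbf{J Souto}, \emph{Heegaard splittings and pseudo-Anosov maps}, Geom. Funct. Anal. 19 (2009) 1195--1228

\bibitem{Otal}
\textbf{J-P Otal}, \emph{Le th\'eor\`eme d'hyperbolisation pour les vari\'et\'es fibr\'ees de dimension 3}, Ast\'erisque 235 (1996)

\bibitem{Rolfsen}
\textbf{D Rolfsen}, \emph{Knots and links}, Publish or Perish, Berkeley (1976)

\bibitem{SW}
\textbf{W Sawin}, \textbf{M\,M Wood}, \emph{Finite quotients of 3--manifold groups}, Invent. Math. 237 (2024) 349--440

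\bibitem{Thurston}
\textbf{W\,P Thurston}, \emph{On the geometry and dynamics of diffeomorphisms of surfaces}, Bull. Amer. Math. Soc. 19 (1988) 417--431

\end{thebibliography}

\end{document}
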